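\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{theorema}{Theorem~A}
\newtheorem*{theoremb}{Theorem~B}

\def\bfb{\mathbf{b}}
\def\eps{\varepsilon}
\def\Rr{\mathbb{R}}
\def\Zz{\mathbb{Z}}
\def\AAA{\mathcal{A}}
\def\GGG{\mathcal{G}}
\def\MMM{\mathcal{M}}
\def\NNN{\mathcal{N}}
\def\PPP{\mathcal{P}}
\def\SSS{\mathcal{S}}
\def\XXX{\mathcal{X}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Rational polytopes with no minimal direction]
{Rational polytopes\\ and translation manifolds\\ with no minimal direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct in every dimension $d\ge4$ a rational polytope, and a connected translation manifold,
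in which every direction has a nowhere dense orbit and uncountably many ergodic invariant measures.
The theorems of Katok and Zemlyakov and of Kerckhoff, Masur and Smillie therefore fail in these dimensions.
In dimension~$3$, the directions with a non-dense orbit can have Hausdorff dimension arbitrarily close to~$2$.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}\label{sec1}

A polytope in $\Rr^d$, not necessarily convex, is called rational if the linear parts of the reflections in its facets generate a finite group.
A billiard orbit with initial direction $\xi$ then takes only the finitely many directions obtained from $\xi$ under this group,
and the billiard flow restricted to these is called the billiard flow in direction~$\xi$.
A closely related object is a translation manifold.
This is a closed manifold obtained from finitely many polytopes in $\Rr^d$ by identifying facets in pairs by translations,
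and it carries a linear flow in every direction.
In either setting, we call an orbit half-infinite if it never hits a singularity in forward time.

For $d=2$, two classical results describe what happens in a typical direction.
The first, proved by Katok and Zemlyakov~\cite{KZ75} in 1975, is about density.

\begin{theorema}
In a rational polygon, or on a connected translation surface, there are at most countably many directions
in which some half-infinite orbit fails to be dense.
\end{theorema}

The second, proved by Kerckhoff, Masur and Smillie~\cite{KMS86} in 1986, is about uniform distribution.

\begin{theoremb}
In a rational polygon, or on a connected translation surface, the flow in almost every direction is uniquely ergodic.
\end{theoremb}

It is natural to ask whether, for $d\ge3$, almost every direction is still minimal, in the sense that every half-infinite orbit is dense,
and uniquely ergodic.
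For a box, this is the Kronecker--Weyl theorem.
For translation $3$-manifolds tiled by unit cubes, Beck and Chen~\cite{BC20} find infinitely many directions of uniform distribution,
and point out that the situation beyond this class is unknown.
Beck, Chen and Yang~\cite{BCY24a} show that in this class every direction with rationally independent coordinates is minimal,
and that almost every direction remains minimal if polygonal barriers are placed on the faces.
They also obtain uniform distribution in some special $3$-manifolds and in right prisms; see \cite{BCY24b,BCY24c}.
Athreya, B\'edaride, Hooper and Hubert~\cite{ABHH25} study right prisms through weak mixing of the base.
They obtain unique ergodicity in almost every direction, together with explicit non-ergodic directions.

All these results are affirmative for typical directions, and all concern spaces lying over a torus or having a product structure.
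We show that for $d\ge4$ the general answer is negative, and that there need not be a single minimal direction.

\begin{thm}\label{thm1}
Let $d\ge4$ and $\eps>0$.
There is a rational polytope $\PPP\subset\Rr^d$, obtained from a cube by removing the interiors of finitely many pairwise disjoint cubes,
with the following property.
For every direction~$\xi$, there is a compact set $K\subset\PPP$ of upper box dimension at most $1+\eps$ such that

\emph{(i)} some half-infinite orbit with initial direction $\xi$ is contained in~$K$; and

\emph{(ii)} the flow in direction $\xi$ has uncountably many ergodic invariant probability measures
under which almost every orbit is defined for all time and is contained in~$K$.
\end{thm}

\begin{thm}\label{thm2}
Let $d\ge4$ and $\eps>0$.
There is a connected translation manifold of dimension~$d$, with singularities only of cone angle $4\pi$ in codimension~$2$,
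whose linear flows have the property in Theorem~\ref{thm1}.
\end{thm}

For $d=3$, our method does not reach a set of directions of positive measure, and the question about almost every direction remains open.
We can show, however, that the exceptional set may be far larger than the countable union of great circles that occurs for cube-tiled manifolds.

\begin{thm}\label{thm3}
Let $\eps>0$.
There is a rational polyhedron in $\Rr^3$ for which the set of initial directions of non-dense half-infinite billiard orbits
has Hausdorff dimension greater than $2-\eps$.
\end{thm}

The invariant measures that we construct are singular, so our results say nothing about ergodicity of the volume.

The idea of the proof is as follows.
On a cross-section, the flow in direction $(1,\theta)$ is a fixed piecewise translation $S$ followed by translation by~$\theta$.
We regard $S$ as one step of a reversible machine, and $\theta$ as a drift which the machine is not told.
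We design $S$ so that, whatever the drift, the machine measures it to high precision, cancels the part measured, and erases the result.
At the same time, it performs one step of a much smaller copy of itself, whose drift $\theta'$ is the rescaled remainder.
Iteration gives a nested sequence of towers of very thin boxes, and hence an orbit with very small closure.

Self-simulating machines were developed by G\'acs~\cite{gacs01} for cellular automata and by Durand, Romashchenko and Shen~\cite{DRS12} for tilings.
Erasing a result by reversing its computation is due to Bennett~\cite{bennett73}.
Computation by means of billiards and mirrors appears in the work of Fredkin and Toffoli~\cite{FT82},
Reif, Tygar and Yoshida~\cite{RTY94}, and Miranda and Ramos~\cite{MR25}, in each case with prescribed initial direction.
We borrow these ideas, but use no theorem from these papers.
The main difficulty here is that one finite system of flat mirrors has to work for an open set of directions.

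\section{Machines with drift}\label{sec2}

Let $k=d-1\ge2$, and fix integers $m\ge m_0\ge1$ satisfying
\begin{equation}\label{eq2.1}
m+m_0+k+39\le km.
\end{equation}
For a first reading, one may take $k=3$ and $m=m_0=42$.
The integer $n$ is sufficiently large in terms of $k$ and~$m$.
In Sections \ref{sec2}--\ref{sec5}, implied constants depend only on $k$ and~$m$.
Write $[M]=\{0,1,\ldots,M-1\}$, where
\begin{displaymath}
M=2^n,\quad D=n^2M,\quad \rho=2^{1/D},\quad \mu=\rho-1,\quad \lambda=\mu^{m+1},\quad R=n^7M.
\end{displaymath}
Since $x/2<2^x-1\le x$ for $0<x\le1$, we have
\begin{equation}\label{eq2.2}
\frac{1}{2D}<\mu\le\frac{1}{D}.
\end{equation}
We call the numbers $\pm\rho^l$, $l=0,1,\ldots,D-1$, \textit{basic}.

\begin{lem}\label{lem2.1}
For $0\le h\le m$, the number $\mu^h$ is a sum of $2^h$ basic numbers.
If $c$ is basic, then $\lambda c$ is a sum of at most $2^{m+2}$ basic numbers.
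\end{lem}

\begin{proof}
Expand the powers of $\rho-1$.
In the second assertion, this gives $2^{m+1}$ terms $\pm\rho^l$ with $l<2D$, and we write $\rho^l=\rho^{l-D}+\rho^{l-D}$ whenever $l\ge D$.
\end{proof}

The machine has $km$ registers, labelled by the pairs $(i,j)$ with $0\le i<m$ and $1\le j\le k$.
Each holds an element of~$[M]$, which we also view as a string of $n$ bits.
By \eqref{eq2.1}, we can give the following names to distinct registers:
\begin{center}
\begin{tabular}{ll}
$C$ & the clock,\\
$O=(O_1,O_2)$ & the code registers,\\
$U_0,\ldots,U_k$ & the advice registers,\\
$A_0,\ldots,A_{m-1}$ & the content registers,\\
$V_0,\ldots,V_{m_0-1}$ & the velocity registers,\\
$B=(B_1,\ldots,B_{16})$ & the answer registers,\\
$W_1,\ldots,W_{18}$ & the work registers,\\
$Z$ & the spare register.
\end{tabular}
\end{center}
For $m_0\le i<m$, the symbol $V_i$ stands for the constant~$0$.
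A \textit{state} is a pair $s=(q,y)$, where $q=(q_{ij})$ lists the values of the registers and $y\in\Rr^k$.
We use the maximum norm on~$\Rr^k$.

An \textit{instruction} has an ordered list $X$ of at most $18$ distinct registers other than~$C$, called its operands, and is of one of three types.

(P) A \textit{permutation} replaces the values of $X$ by their image under a bijection~$\pi$.

(S) A \textit{shift} adds $cF(X)$ to one coordinate~$y_j$.
Here $c$ is basic, and $F$ is an integer valued function with $\vert F\vert\le n^5M$.

(T) A \textit{test} of $y_j$ has one operand, and flips a specified bit of it if $y_j>0$.
Every test is declared to be either \textit{reading} or \textit{erasing}.

The functions $\pi$ and $F$ are called \textit{tables}.
The identity permutation with no operand is the idle instruction.
Note that every instruction acts bijectively on states.

A \textit{program} of length~$L$, where $2\le L\le M$, assigns an instruction $\Pi(t,o)$ to every $t\in[L]$ and $o\in[M]^2$,
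subject to the following condition.

($*$) For each~$t$, either $\Pi(t,o)$ is independent of~$o$, or none of the instructions $\Pi(t,o)$ has $O_1$ or $O_2$ among its operands.

Let $Q$ be the set of all $q$ in which $C<L$.
The map $S:Q\times\Rr^k\to Q\times\Rr^k$ executes the instruction $\Pi(C,O)$, and then increases $C$ by $1$ modulo~$L$.
By~($*$), the instruction executed can be recovered from the new value of~$q$, so $S$ is a bijection.
For a \textit{drift} $\theta\in\Rr^k$, let $T_\theta$ be the map $S$ followed by the addition of $\theta$ to~$y$.

A state is \textit{regular} if its instruction is not a test, or if it is a test of~$y_j$, $y_j\ne0$, and the specified bit is $0$
before a reading test or $0$ after an erasing test.
A state is \textit{good} if it is regular and $\vert y\vert\le R$.

The following result is proved in Sections \ref{sec3}--\ref{sec5}.

\begin{lem}\label{lem2.2}
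There are a program of length $L=O(n)$ and a set $\Theta\subset[0,\eta)$, where $\eta=L/\mu$, with the following properties.

\emph{(i)} If $m_0=m$, then $\Theta=[0,\eta)$.
In general, the Hausdorff dimension of $\Theta^k$ is at least $km_0\log M/\log(L/\lambda)$.

\emph{(ii)} For every $\theta\in\Theta^k$, there is a compact set $K_\theta\subset Q\times[-R,R]^k$ of upper box dimension at most
$\log(4L)/\log(1/\lambda)$ which contains a forward $T_\theta$-orbit of good states.
Furthermore, uncountably many ergodic $T_\theta$-invariant probability measures are carried by the good states in~$K_\theta$.
\end{lem}

\section{Digits, probes and visits}\label{sec3}

The length $L=O(n)$, and certain times $t_1,\ldots,t_k\in[L]$, will be fixed in Section~\ref{sec4} by counting instructions.
This count does not depend on the values of any table, so we may use these numbers from now on.
Note that $\eta\le2Ln^2M$.

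For $\theta\in[0,\eta)$, choose integers $w_0,\ldots,w_m\ge0$ greedily, so that
$0\le\theta-\sum_{i\le h}w_i\mu^i<\mu^h$ for $h=0,\ldots,m$.
Then every $w_i<\eta$, and
\begin{equation}\label{eq3.1}
\theta=\widehat\theta+\frac{\lambda}{L}\theta',
\quad\mbox{where}\quad
\widehat\theta=\sum_{i=0}^mw_i\mu^i
\quad\mbox{and}\quad
\theta'\in[0,\eta).
\end{equation}
Write $w_i=Mu_i+v_i$, where $v_i\in[M]$ and $0\le u_i<2Ln^2$.
Let $\Theta$ be the set of $\theta\in[0,\eta)$ such that each of the numbers $\theta,\theta',\theta'',\ldots$ has $v_i=0$ for $m_0\le i<m$.
Thus $\theta\in\Theta$ implies $\theta'\in\Theta$.

For a vector $\theta\in\Theta^k$, we apply this notation to each coordinate~$\theta_j$, and add a subscript~$j$.
There are at most $(2Ln^2)^{k(m+1)}\le M$ possible arrays $(u_{ij})$, and we fix an injection from these to~$[M]$.
We say that the machine \textit{holds the advice for}~$\theta$ if $U_0$ holds the image of $(u_{ij})$, and $U_j$ holds $v_{mj}$ for $j=1,\ldots,k$.
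The advice determines the number $\kappa_j$ given by
\begin{equation}\label{eq3.2}
\kappa_j=\sum_{i=0}^mMu_{ij}\mu^i+v_{mj}\mu^m,
\quad\mbox{so that}\quad
\widehat\theta_j=\kappa_j+\sum_{i=0}^{m-1}v_{ij}\mu^i.
\end{equation}
The remaining digits $v_{ij}$ are too many to be stored, and have to be measured, one coordinate at a time.

An \textit{offset} is a sum $\Delta$ of at most $2m+3$ terms $\mu^hF(X)$, where $0\le h\le m$ and $F$ is a table as in~(S).
For example, if $\tau$ is an integer with $\vert\tau\vert\le L$, then $\tau\kappa_j$ is a sum of $m+2$ such terms.
Their tables depend on the advice registers, vanish at values that are not advice, and are of size $O(n^4M)$.
By Lemma~\ref{lem2.1}, an offset can be added to or subtracted from $y_j$ by exactly
\begin{displaymath}
p=(2m+3)2^m
\end{displaymath}
instructions, some possibly idle.
An \textit{aimed test} of $y_j$ with offset $\Delta$ subtracts $\Delta$ from~$y_j$, tests~$y_j$, and adds $\Delta$ back.
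It consists of $2p+1$ instructions, with the test in the middle.
The offset will never depend on the bit being flipped.

We shall consider $L$ consecutive steps of $T_\theta$ starting with $C=0$, and \textit{time} $t$ refers to the state after $t$ steps.
We say that at time~$t$, coordinate $j$ has \textit{content} $(a_0,\ldots,a_{m-1})\in[M]^m$, \textit{reference time} $t^*\in\{0,L\}$
and \textit{tail} $z\in[-2R,2R]$ if
\begin{equation}\label{eq3.3}
y_j=\sum_{i=0}^{m-1}a_i\mu^i+(t-t^*)\widehat\theta_j+\lambda\left(z+\frac{t-t_j}{L}\theta'_j\right).
\end{equation}
By \eqref{eq3.1}, this relation persists, with the same content, reference time and tail, as long as no net shift is applied to~$y_j$.

The machine can make only one test at a time, while $y_j$ keeps moving.
The next lemma allows it to find a digit of the content and a digit of the drift together.

\begin{lem}\label{lem3.1}
Let $\tau_1,\ldots,\tau_{16n}$ be distinct integers.
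There are functions $\alpha_e,\beta_e:\{0,1\}^{e-1}\to[M]$, $e=1,\ldots,16n$, with the following property.
For $(a,v)\in[M]^2$, define the bits $\gamma_1,\ldots,\gamma_{16n}$ successively by
\begin{displaymath}
\gamma_e=1
\quad\mbox{if and only if}\quad
a+\tau_ev>\alpha_e+\tau_e\beta_e,
\end{displaymath}
where $\alpha_e$ and $\beta_e$ are evaluated at $(\gamma_1,\ldots,\gamma_{e-1})$.
Then the string $\gamma(a,v)=(\gamma_1,\ldots,\gamma_{16n})$ determines $(a,v)$.
\end{lem}

\begin{proof}
We choose the comparisons two at a time.
Let $\SSS$ be the set of pairs $(a,v)$ consistent with $\gamma_1,\ldots,\gamma_{e-1}$, and suppose that $N=\vert\SSS\vert\ge2$.
A level set of $a+\tau_ev$ and a level set of $a+\tau_{e+1}v$ have at most one point in common.
So for one of these two forms, every level set contains at most $\lfloor(N+1)/2\rfloor\le2N/3$ points of~$\SSS$.
Let $c$ be the least number such that this form is at most $c$ at $N/6$ or more points of~$\SSS$.
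Then $c$ is the value of the form at some $(\alpha,\beta)\in\SSS$, and comparison with $c$ divides $\SSS$ into two parts, each of size at most $5N/6$.
The other comparison is arbitrary.
Since $(5/6)^{8n}M^2<1$, at most one pair is left after $8n$ rounds.
\end{proof}

\begin{lem}\label{lem3.2}
For given $j$, $t^*$ and starting time, there are two sequences of $m(16n(2p+1)+1)$ instructions, called \emph{opening} and \emph{closing},
which use $O(n)$ tables, do not depend on~$\theta$, and have the following properties.
Suppose that the machine holds the advice for $\theta\in\Theta^k$, that $B=0$, and that \eqref{eq3.3} holds at the start.

\emph{(i)} If all $A_i$ and $V_i$ are $0$, then opening ends with $A_i=a_i$ and $V_i=v_{ij}$ for all $i<m$, and with $B=0$.

\emph{(ii)} If $A_i=a_i$ and $V_i=v_{ij}$ for all $i<m$, then closing ends with all $A_i$, $V_i$ and $B$ equal to~$0$.

In both cases, no other register apart from the clock changes, and the net shift is~$0$.
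Every test is made at a regular state with $\vert y_j\vert\ge\mu^m$.
The values of the registers and of the shifts do not depend on the tail.
\end{lem}

\begin{proof}
Let $0\le i<m$, and suppose that $A_h=a_h$ and $V_h=v_{hj}$ for all $h<i$.
Suppose that $16n$ distinct test times are given, listed in some order, and let $\tau_e$ be the $e$-th of them minus~$t^*$.
Take $\alpha_e$ and $\beta_e$ from Lemma~\ref{lem3.1}, as functions of the first $e-1$ bits of~$B$.
The $e$-th \textit{probe} is the aimed test of $y_j$ which acts on the $e$-th bit of $B$ and has offset
\begin{displaymath}
\Delta=\tau_e\kappa_j+\sum_{h<i}(A_h+\tau_eV_h)\mu^h+(\alpha_e+\tau_e\beta_e)\mu^i+\frac{D}{2}\mu^{i+1}.
\end{displaymath}
This has at most $2m+3$ terms.
By \eqref{eq3.2} and \eqref{eq3.3}, the number actually tested is
\begin{displaymath}
\mu^i\left((a_i+\tau_ev_{ij})-(\alpha_e+\tau_e\beta_e)-\frac{D\mu}{2}+r\right),
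\end{displaymath}
where
\begin{displaymath}
\vert r\vert\le\sum_{i<h<m}(L+1)M\mu^{h-i}+\mu^2(2R+\eta)=O(1/n).
\end{displaymath}
So $\vert r\vert<1/8$, while $1/4<D\mu/2\le1/2$ by \eqref{eq2.2}.
It follows that the number tested has absolute value at least $\mu^i/8\ge\mu^m$,
and is positive precisely when $a_i+\tau_ev_{ij}>\alpha_e+\tau_e\beta_e$.
Hence, if the first $e-1$ bits of $B$ agree with those of $\gamma(a_i,v_{ij})$, the probe flips the $e$-th bit precisely when $\gamma_e=1$.

For opening, we treat $i=0,1,\ldots,m-1$ in turn.
We run the probes $e=1,\ldots,16n$ with reading tests, after which $B=\gamma(a_i,v_{ij})$.
We then apply to $(B,A_i,V_i)$ a permutation which sends $(\gamma(a,v),0,0)$ to $(0,a,v)$ for all $(a,v)$.
It exists since $\gamma$ is injective.
For $i\ge m_0$, we omit $V_i$ and consider only $v=0$.

For closing, we treat $i=m-1,\ldots,1,0$ in turn, and list the next $16n$ test times in decreasing order.
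With the corresponding function~$\gamma$, we first apply a permutation which sends $(0,a,v)$ to $(\gamma(a,v),0,0)$.
We then run the probes $e=16n,\ldots,1$ with erasing tests.
Each of them leaves its bit equal to~$0$.
\end{proof}

A \textit{visit} to coordinate $j$ consists of five parts: opening, subtraction of the offset $\sum_iA_i\mu^i$ from~$y_j$,
a \textit{core} of $2p+1$ instructions, addition of $\sum_iA_i\mu^i$ to~$y_j$, and closing.
At the start of the core, coordinate $j$ has content~$0$, its former content is in the registers~$A_i$,
and $\tau\widehat\theta_j=\tau\kappa_j+\sum_i\tau V_i\mu^i$ is available as an offset.
Whatever the registers $A_i$ hold at the end of the core becomes the new content.
Cores are padded with idle instructions when necessary.
A \textit{sweep} consists of visits to the coordinates $j=1,\ldots,k$ in turn.

\section{A machine that simulates itself}\label{sec4}

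The contents of the $k$ coordinates together make up $km$ elements of~$[M]$.
We use the $i$-th digit of the content of coordinate $j$ to store the register $(i,j)$ of a second, simulated machine.
This is the reason for the condition \eqref{eq2.1}.

For a list $X=(X_1,\ldots,X_h)$ of at most $18$ distinct registers, the \textit{exchange sweep for}~$X$ is defined as follows.
In the core of the visit to coordinate~$j$, swap $A_i$ and $W_e$ for every $e$ such that $X_e$ has label $(i,j)$.
The sweep thus exchanges the stored values of $X_1,\ldots,X_h$ with the values of $W_1,\ldots,W_h$.

The \textit{execution sweep for} an instruction $g$ with $h$ operands has only one non-idle core, which depends on the type of~$g$.

(P) If $g$ has table~$\pi$, then the core for coordinate $1$ applies $\pi$ to $(W_1,\ldots,W_h)$.

(S) If $g$ adds $cF(X)$ to~$y_j$, then the core for coordinate $j$ adds $\lambda cF(W_1,\ldots,W_h)$ to~$y_j$.
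By Lemma~\ref{lem2.1}, this takes at most $2^{m+2}$ shifts, all with the same table~$F$.

(T) If $g$ is a test of~$y_j$, then the core for coordinate $j$ is the aimed test of $y_j$ with operand $W_1$ and offset $t_j\widehat\theta_j$.
It acts on the same bit as~$g$, and is reading or erasing as $g$ is.

The program consists of the nine stages below.
Stages 2 and 8 are single instructions, and the other seven are sweeps, so that
\begin{displaymath}
L=7k\bigl(2m(16n(2p+1)+1)+4p+1\bigr)+2=O(n).
\end{displaymath}
We let $t_j$ be the time of the middle instruction of the core for coordinate $j$ in Stage~5.
All openings, and all closings outside Stage~9, use the reference time $t^*=0$.

The tables that we need are the identity, the swap, those of the $7k$ openings and closings,
those of the offsets $\sum_iA_i\mu^i$, $t_j\widehat\theta_j$ and $L\widehat\theta_j$,
and two permutations of $[M]^5$ which for the moment have only the names $\pi_2$ and~$\pi_8$.
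There are $O(n)$ tables in this list.
Let $\Sigma$ consist of all tests, and all instructions formed with a table in the list, where tables are identified by name.
Then $\vert\Sigma\vert=O(nD)\le M^2$.
We give each $g\in\Sigma$ a distinct code $\langle g\rangle\in[M]^2$, and let all unused codes stand for the idle instruction.
In Stages 4--6, the letter $g$ denotes the instruction whose code is held in~$O$.

\begin{enumerate}
\item[1.] The exchange sweep for $(C,O_1,O_2)$.
\item[2.] The permutation $\pi_2$, applied to $(W_1,W_2,W_3,O_1,O_2)$.
\item[3.] The exchange sweep for $(C,O_1,O_2)$.
\item[4.] The exchange sweep for the list of operands of~$g$.
\item[5.] The execution sweep for~$g$.
\item[6.] The exchange sweep for the list of operands of~$g$.
\item[7.] The exchange sweep for $(C,O_1,O_2)$.
\item[8.] The permutation $\pi_8$, applied to $(W_1,W_2,W_3,O_1,O_2)$.
\item[9.] The exchange sweep for $(C,O_1,O_2)$, modified as follows.
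The core for coordinate $j$ also subtracts $L\widehat\theta_j$ from~$y_j$, and the closing uses the reference time $t^*=L$.
\end{enumerate}

This defines $\Pi(t,o)\in\Sigma$ for all $t$ and~$o$, without reference to the values of $\pi_2$ and~$\pi_8$.
We may therefore now define, for $t<L$ and $o,o^*\in[M]^2$,
\begin{align*}
\pi_2(t,o,o^*)&=(t,\ o,\ o^*+\langle\Pi(t,o)\rangle),\\
\pi_8(t,o,o^*)&=(t+1\bmod L,\ o,\ o^*-\langle\Pi(t,o)\rangle),
\end{align*}
with addition in $[M]^2$ taken modulo~$M$, and let both be the identity for $t\ge L$.
The registers $O_1$ and $O_2$ are operands only in Stages 2 and~8, so ($*$) holds.
The register $Z$ is never an operand.

For $\theta\in\Theta^k$ and $\zeta\in\{0,1\}$, let $q_{\theta,\zeta}\in Q$ hold the advice for~$\theta$, have $Z=\zeta$, and have all other registers equal to~$0$.
Define the encoding
\begin{equation}\label{eq4.1}
E_{\theta,\zeta}(q',y')=(q_{\theta,\zeta},f(\theta,q')+\lambda y'),
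\end{equation}
where
\begin{displaymath}
f_j(\theta,q')=\sum_{i=0}^{m-1}q'_{ij}\mu^i-\frac{\lambda t_j}{L}\theta'_j,
\quad
j=1,\ldots,k.
\end{displaymath}
We have $\vert f\vert\le3M$.
Distinct values of $q'$ give values of $f$ at distance at least $\mu^{m-1}/2>2\lambda R$.
So $E_{\theta,\zeta}$ is a continuous injection of $Q\times[-R,R]^k$ into itself.

\begin{lem}\label{lem4.1}
Let $\theta\in\Theta^k$ and $\zeta\in\{0,1\}$, let $s'=(q',y')$ be a good state with instruction~$g$, and write $s_t=T_\theta^tE_{\theta,\zeta}(s')$.

\emph{(i)} The states $s_0,\ldots,s_{L-1}$ are good, and $s_L=E_{\theta,\zeta}(T_{\theta'}s')$.

\emph{(ii)} At every test made at these states, the coordinate tested has absolute value at least~$\mu^m$, with one exception.
If $g$ is a test of coordinate~$j$, then the test at time $t_j$ has $y_j=\lambda y'_j$.

\emph{(iii)} For $0\le t<L$, we have $s_t=(q_t,c_t+\lambda y')$, where $q_t$ and $c_t$ depend only on $\theta$, $\zeta$, $t$, $q'$ and,
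if $g$ is a test of coordinate~$j$, the sign of~$y'_j$.
\end{lem}

\begin{proof}
At time~$0$, coordinate $j$ has content $(q'_{0j},\ldots,q'_{m-1,j})$, reference time $0$ and tail~$y'_j$.
We follow the nine stages, applying Lemma~\ref{lem3.2} to each visit.

Stage~1 brings the simulated values of $C$, $O_1$ and $O_2$ into $W_1$, $W_2$ and~$W_3$.
Stage~2 changes $O$ from $0$ to~$\langle g\rangle$.
Stage~3 restores the contents and clears the work registers.
Stage~4 brings the simulated operands of $g$ into the work registers.

Consider Stage~5.
If $g$ is a permutation, it is applied to these values.
If $g$ adds $cF$ to~$y'_j$, then the tail of coordinate $j$ changes from $y'_j$ to $y'_j+cF$, which has absolute value at most $R+2n^5M\le2R$.
Suppose that $g$ is a test of coordinate~$j$.
At time $t_j$ the content is $0$ and the offset $t_j\widehat\theta_j$ has been subtracted, so \eqref{eq3.3} gives $y_j=\lambda y'_j$.
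The test therefore acts on $W_1$ exactly as $g$ acts on its operand, and the state is regular because $s'$ is.

Stage~6 stores the new values of the operands and clears the work registers.
At this point, the contents and tails describe the state obtained by applying $g$ to~$s'$.
The simulated clock has not changed.
If the simulated code registers have changed, then by ($*$) the instruction at this value of the clock does not depend on them.
In either case, after Stage~7, Stage~8 subtracts $\langle g\rangle$ from~$O$, which becomes~$0$, and advances the simulated clock.
Stage~9 stores the result, clears the work registers, and changes every reference time from $0$ to~$L$.

Write $S(s')=(q'',y'')$.
At time~$L$, the registers are again given by $q_{\theta,\zeta}$, and by \eqref{eq3.3},
\begin{displaymath}
y_j=\sum_{i=0}^{m-1}q''_{ij}\mu^i+\lambda\left(y''_j+\frac{L-t_j}{L}\theta'_j\right)=f_j(\theta,q'')+\lambda(y''_j+\theta'_j).
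\end{displaymath}
This says that $s_L=E_{\theta,\zeta}(T_{\theta'}s')$.
A single step changes $y$ by at most $2n^5M+\eta$, so throughout we have
\begin{displaymath}
\vert y\vert\le3M+\lambda R+L(2n^5M+\eta)\le R.
\end{displaymath}
All tests apart from the one just considered belong to openings and closings, so (i) and (ii) follow from Lemma~\ref{lem3.2}.
By the same lemma, the registers and the shifts depend on $y'$ only through the outcome of that one test, and this gives~(iii).
\end{proof}

\section{Iterating the simulation}\label{sec5}

In this section, we prove Lemma~\ref{lem2.2}.

\begin{proof}[Proof of Lemma~\ref{lem2.2}\emph{(i)}]
The first assertion holds by the definition of~$\Theta$.
For the second, consider the $M^{m_0}$ maps
\begin{displaymath}
x\mapsto\sum_{i<m_0}v_i\mu^i+\frac{\lambda}{L}x,
\quad
v_i\in[M],
\end{displaymath}
of the interval $[0,2M]\subset[0,\eta)$ into itself.
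For $0\le h\le m$, the terms that follow $\mu^h$ add up to at most $3M\mu^{h+1}<\mu^h$.
So the image $\theta$ of $x$ has digits $w_i=v_i$ for $i<m_0$ and $w_i=0$ for $m_0\le i\le m$, and has $\theta'=x$.
It follows that the maps have disjoint images, and that their attractor $\Theta_0$ lies in~$\Theta$.
Then $\Theta_0^k$ is the attractor of $M^{km_0}$ similarities of ratio $\lambda/L$ with disjoint images.
Such a set has Hausdorff dimension $\log(M^{km_0})/\log(L/\lambda)$; see Hutchinson~\cite{hutchinson81}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem2.2}\emph{(ii)}]
Let $\theta^{(l)}$ be obtained by applying $\theta\mapsto\theta'$ $l$ times.
For a sequence $\omega=(\omega_0,\omega_1,\ldots)$ of bits, write $\omega'=(\omega_1,\omega_2,\ldots)$, and put
\begin{displaymath}
s(\theta,\omega)=\left(q_{\theta,\omega_0},\ \sum_{l=0}^\infty\lambda^lf\bigl(\theta^{(l)},q_{\theta^{(l+1)},\omega_{l+1}}\bigr)\right).
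\end{displaymath}
Then $s(\theta,\omega)=E_{\theta,\omega_0}(s(\theta',\omega'))$ by \eqref{eq4.1}.
This state is good, since it has $\vert y\vert\le6M$ and the first instruction of the program is not a test.
Suppose that for all $\theta$ and~$\omega$, the first $N$ states of the $T_\theta$-orbit of $s(\theta,\omega)$ are good.
Then by Lemma~\ref{lem4.1}(i), so are the first~$LN$.
Hence the whole forward orbit, which we denote by $\Omega(\theta,\omega)$, consists of good states, and
\begin{equation}\label{eq5.1}
T_\theta^{LN}s(\theta,\omega)=E_{\theta,\omega_0}\bigl(T_{\theta'}^Ns(\theta',\omega')\bigr),
\quad
N=0,1,2,\ldots.
\end{equation}

Let $K_\theta$ be the closure of $\Omega_\theta=\bigcup_\omega\Omega(\theta,\omega)$.
We claim that for every $\theta$ and $l\ge0$, the set $\Omega_\theta$ is covered by $\vert Q\vert(4L)^l$ sets of the form $\{q\}\times I$,
where $I$ is an axis-parallel cube of side $2R\lambda^l$.
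This is clear for $l=0$.
By \eqref{eq5.1}, every point of $\Omega_\theta$ has the form $T_\theta^tE_{\theta,\zeta}(s')$ with $s'\in\Omega_{\theta'}$.
There are $L$ choices of~$t$, two of~$\zeta$, and at most two of the sign in Lemma~\ref{lem4.1}(iii).
So each set in a cover of $\Omega_{\theta'}$ gives rise to at most $4L$ sets, smaller by the factor~$\lambda$, in a cover of~$\Omega_\theta$.
The claim follows, and with it the bound on the dimension of~$K_\theta$.

Next, we construct invariant measures.
Let $\NNN_l$ be the open set of states whose instruction is a test of some coordinate $y_j$ with $\vert y_j\vert<\lambda^l\mu^m$,
and let $\NNN=\bigcap_l\NNN_l$.
Off the closed set~$\NNN$, the map $T_\theta$ is continuous and regularity is a locally constant property.
By Lemma~\ref{lem4.1}(ii) and induction on~$l$, at most $L^{N-l}$ of the first $L^N$ states of $\Omega(\theta,\omega)$ lie in~$\NNN_l$, for $0\le l\le N$.
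Let $\nu_\omega$ be a weak limit point, as $N\to\infty$, of the uniform measures on these $L^N$ states.
Then $\nu_\omega(\NNN_l)\le L^{-l}$, so $\nu_\omega(\NNN)=0$, and consequently $\nu_\omega$ is $T_\theta$-invariant.

Let $K(\theta,\omega)$ be the closure of $\Omega(\theta,\omega)$, and let $K^\circ(\theta,\omega)$ be the set of its points
whose forward orbit avoids~$\NNN$.
By continuity, such an orbit stays in $K(\theta,\omega)$ and consists of good states.
As $\nu_\omega$ is carried by $K^\circ(\theta,\omega)$, so is some ergodic component of~$\nu_\omega$.
It remains to show that the sets $K^\circ(\theta,\omega)$ are pairwise disjoint as $\omega$ varies.

Consider the compact sets
\begin{displaymath}
Y_l(\theta,\omega)=E_{\theta,\omega_0}\circ E_{\theta',\omega_1}\circ\ldots\circ E_{\theta^{(l)},\omega_l}\bigl(Q\times[-R,R]^k\bigr).
\end{displaymath}
By \eqref{eq5.1}, the orbit $\Omega(\theta,\omega)$ visits $Y_l(\theta,\omega)$ every $L^{l+1}$ steps.
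By continuity, the forward orbit of any point of $K^\circ(\theta,\omega)$ also meets $Y_l(\theta,\omega)$.
On the other hand, if $\widetilde\omega$ first differs from $\omega$ in place~$l$, then $K(\theta,\widetilde\omega)$ is disjoint from $Y_l(\theta,\omega)$.
For $l=0$, this holds because the register $Z$ is constant along orbits.
For $l\ge1$, it follows by induction, since $E_{\theta,\omega_0}$ is injective, and the part of $K(\theta,\widetilde\omega)$
on which $C=0$ is $E_{\theta,\omega_0}(K(\theta',\widetilde\omega'))$.
Hence $K^\circ(\theta,\omega)$ and $K^\circ(\theta,\widetilde\omega)$ are disjoint.
\end{proof}

\section{From machines to billiards}\label{sec6}

We now fix~$n$, and the program given by Lemma~\ref{lem2.2}.
For $\theta\in\Theta^k$, let $\XXX_\theta$ be the set of states $s$ such that $T_\theta^ls$ is good for every $l\ge-1$.

Suppose that a billiard flow or a linear flow is given.
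A \textit{realization} of $T_\theta$ is an injective Borel map $\Phi$ from $\XXX_\theta$ to its phase space, together with a number $\Lambda>0$,
satisfying two conditions.
First, the orbit of $\Phi(s)$ is defined up to time~$\Lambda$, when it makes its first return to $\Phi(\XXX_\theta)$, at the point $\Phi(T_\theta s)$.
Second, $\XXX_\theta$ is a union of finitely many pieces on each of which the position of this orbit at time $t\in[0,\Lambda]$
is a Lipschitz function of $(y,t)$.

\begin{lem}\label{lem6.1}
Suppose that $T_\theta$ has a realization.
Then there is a compact set $K$ of upper box dimension at most $1+\log(4L)/\log(1/\lambda)$ which contains the half-infinite orbit of a point of $\Phi(\XXX_\theta)$.
Furthermore, the flow has uncountably many ergodic invariant probability measures under which almost every orbit is defined for all time,
meets $\Phi(\XXX_\theta)$, and is contained in~$K$.
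\end{lem}

\begin{proof}
Let $K$ be the closure of the set of positions, at times $0\le t\le\Lambda$, of the orbits of $\Phi(s)$, $s\in\XXX_\theta\cap K_\theta$.
This set is a finite union of Lipschitz images of subsets of $K_\theta\times[0,\Lambda]$, which gives the bound on the dimension.
The orbit in Lemma~\ref{lem2.2}(ii), with its first state omitted, lies in $\XXX_\theta\cap K_\theta$.
Each of the measures there is carried by states whose full orbit lies in this set.
The suspensions of these measures are ergodic, and they remain distinct in the phase space, since $\Phi$ is injective and $\Lambda$ is the first return time.
\end{proof}

Let $e_0,\ldots,e_k$ be the standard basis of~$\Rr^d$, and let $G$ be the group of signed permutations of the coordinates.
It is generated by the reflections along the roots $\pm e_i$ and $\pm e_i\pm e_l$, $i\ne l$.
A cube is \textit{aligned} if each of its facets is orthogonal to a root.
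Fix a vector $\xi\in\Rr^d$ with $\xi_0=1$.
Our aim is to realize $T_\theta$ by billiard outside finitely many aligned cubes, in a direction close to~$\xi$.

We call the elements of $G$ \textit{frames}.
A \textit{move} replaces a frame $g$ by $\sigma g$, where $\sigma\in G$ is a reflection and $\sigma g\xi\ne\pm g\xi$.
Moves can be reversed.
Let $\GGG$ be the set of frames that can be reached from the identity by moves.

\begin{lem}\label{lem6.2}
We have $\GGG\xi=G\xi$.
\end{lem}

\begin{proof}
It suffices to show that $\sigma g\xi\in\GGG\xi$ for every $g\in\GGG$ and every reflection $\sigma\in G$.
This is clear unless $\sigma g\xi=-g\xi$, in which case $g\xi$ is parallel to a root.
Up to symmetry, this root is $e_0$ or $e_0+e_1$.
These are reversed by the pairs of moves $e_0\to e_1\to-e_0$ and $e_0+e_1\to-e_0+e_1\to-e_0-e_1$.
\end{proof}

We next form a directed graph with edge set~$Q$.
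Its vertices, called \textit{junctions}, describe the steps of $S$ at regular states, and are of three kinds.

If the instruction at $q$ is not a test, then $S(q,y)=(q^+,y+c)$, with $q^+$ and $c$ independent of~$y$.
We form a \textit{plain junction} with incoming edge $q$ and outgoing edge~$q^+$, and put $c(q^+)=c$.

If the instruction at $q$ is a reading test of $y_j$ and the specified bit is~$0$, we form a \textit{fork}.
It has incoming edge~$q$, and outgoing edges $q_-$ and $q_+$ corresponding to $y_j<0$ and $y_j>0$.

If $q_-$ and $q_+$ have the same erasing test of $y_j$ as their instruction, and differ only in that the specified bit is $0$ and $1$ respectively,
we form a \textit{join}.
It has incoming edges $q_-$ and~$q_+$, and one outgoing edge.
At a regular state $(q_\pm,y)$, the sign of $y_j$ is~$\pm$.

For edges $q$ that do not leave a plain junction, put $c(q)=0$.
By~($*$), every edge leaves at most one junction and enters at most one junction.
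We discard the edges that lack either end, and the junctions that are left with no edge.
If $(q,y)\in\XXX_\theta$, then the edge $q$ has not been discarded.

Each junction $J$ will be placed at a point $P_J\in\Rr^d$.
For a velocity $\xi^*$ close to $\xi$ with $\xi^*_0=1$, and a small scale $\delta>0$, we call
\begin{displaymath}
t\mapsto P+g\bigl((0,\delta y)+t\xi^*\bigr)
\end{displaymath}
the \textit{line with coordinate $y$ at} $(P,g)$.
Reflection in a hyperplane through $P$ with linear part $\sigma$ takes it to the line with coordinate $y$ at $(P,\sigma g)$.
We now assign a frame to each end of each edge, and an obstacle to each fork and each join.

At a plain junction, both frames are the identity~$1$, and there is no obstacle.

Consider a fork that tests~$y_j$.
In the plane spanned by $e_0$ and~$e_j$, choose orthonormal vectors $\bfb_1$ and~$\bfb_2$, each parallel to a root,
such that $\xi\cdot\bfb_1>0$ and $\xi\cdot\bfb_2>0$.
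This is possible since $\xi_0\ne0$, and the roots in this plane are spaced at angles~$\pi/4$.
The obstacle is a small aligned cube which agrees near $P_J$ with the wedge
\begin{displaymath}
\{P_J+x:x\cdot\bfb_1\ge0,\ x\cdot\bfb_2\ge0\}.
\end{displaymath}
If $y_j\ne0$, the line with coordinate $y$ at $(P_J,1)$ misses the edge of the wedge, and enters the wedge through one of its two facets.
The facet depends only on the sign of~$y_j$, and we denote the corresponding reflections by $\sigma_-$ and~$\sigma_+$.
After reflection, the orbit leaves the obstacle along the line with coordinate $y$ at $(P_J,\sigma_\pm)$.
We give the incoming edge the frame~$1$, and the outgoing edge $q_\pm$ the frame~$\sigma_\pm$.

At a join, we use the opposite wedge and reverse time.
Thus there are reflections $\sigma_\pm$ such that, if $y_j$ has sign~$\pm$, the line with coordinate $y$ at $(P_J,\sigma_\pm)$
is reflected by the obstacle into the line with coordinate $y$ at $(P_J,1)$.
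We give the incoming edge $q_\pm$ the frame~$\sigma_\pm$, and the outgoing edge the frame~$1$.

In both cases, $\xi$ is neither orthogonal nor parallel to $\bfb_1$ or~$\bfb_2$.
So $\sigma_\pm\in\GGG$, and the vectors $-\xi$, $\sigma_-\xi$ and $\sigma_+\xi$ are distinct.

A \textit{wire} for an edge from $J$ to $J^*$ is a polygonal path from $P_J$ to~$P_{J^*}$ whose segments are the vectors
$\ell_1g_1\xi,\ldots,\ell_hg_h\xi$, where every $\ell_i>0$, the frames $g_1$ and $g_h$ are those assigned to the two ends,
and each $g_{i+1}$ is obtained from $g_i$ by a move.
Its \textit{duration} is $\ell_1+\ldots+\ell_h$.
The \textit{nodes} are the points $P_J$ and the corners of the wires.
Two segments at a corner are never parallel, and two segments at a point $P_J$ never leave it in the same direction.

A \textit{block} is a run of consecutive segments in which every vector of $G\xi$ occurs as some~$g_i\xi$.
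The set $G\xi$ is symmetric about $0$ and spans~$\Rr^d$.
So by changing the numbers $\ell_i$ within a block, and allowing them to be any real numbers,
we can change the endpoint and the duration of a wire by arbitrary amounts.

\begin{lem}\label{lem6.3}
The points $P_J$ and the wires can be chosen so that every wire contains a block, all wires have the same duration~$\Lambda$,
and no node lies on a segment of which it is not an end.
\end{lem}

\begin{proof}
By Lemma~\ref{lem6.2}, we can fix for every edge a sequence of frames, with the required first and last terms, that contains three disjoint blocks.
Start with arbitrary points $P_J$ and with all $\ell_i=1$.
By increasing some of the $\ell_i$ in a block, we make each wire end at the correct point.
By increasing the $\ell_i$ of two opposite segments equally, we then bring all durations to a common value~$\Lambda$.

Let $\AAA$ be the affine space of all choices of points $P_J$ and real numbers $\ell_i$ for which every wire has the correct ends and duration~$\Lambda$.
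The choices with all $\ell_i>0$ form a non-empty open subset of~$\AAA$.
Let $N$ be a node, and $I$ a segment of which $N$ is not an end.
It suffices to show that the choices in this subset with $N\in I$ lie in a proper affine subspace of~$\AAA$.

From each wire, remove a block which does not contain $I$ and does not have $N$ as an interior corner.
What remains is a union of trees, one for each junction.
Within~$\AAA$, the points $P_J$ and the remaining $\ell_i$ can be prescribed freely, since the removed blocks can absorb any change.
The condition that $N$ lies on the line containing $I$ is affine.
If $N$ and $I$ are in different trees, we can violate it by translating one tree.
If they are in the same tree, and the path joining them has a segment not parallel to~$I$, we can violate it by changing that segment.
In the remaining case, the path continues in a straight line away from~$I$, and so $N\not\in I$ whenever all $\ell_i>0$.
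\end{proof}

\begin{lem}\label{lem6.4}
Let $\theta^*=(\eta/2,\ldots,\eta/2)\in\Rr^k$.
There are finitely many pairwise disjoint aligned cubes, a ball containing them, and numbers $\delta,\Lambda>0$ with the following property.
For every $\theta\in\Theta^k$, the map $T_\theta$ has a realization in the billiard outside these cubes,
whose orbits stay in the ball and at some times have velocity
\begin{displaymath}
\xi_\theta=\xi+\frac{\delta}{\Lambda}(0,\theta-\theta^*).
\end{displaymath}
\end{lem}

\begin{proof}
Take the wires in Lemma~\ref{lem6.3}.
At a corner with move $g_{i+1}=\sigma g_i$, the two segments lie on the same side of the hyperplane through the corner with linear part~$\sigma$.
On the other side, we place an aligned cube having the corner as the centre of a facet in this hyperplane.
Take these cubes, and those at the forks and joins, so small that they are pairwise disjoint, and each meets the wires only at its own node.
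Choose also $b>0$ so small that, for each edge entering a junction $J$ with frame~$g$,
the point $P_J-bg\xi$ lies inside the last segment of its wire and on no other segment.

We choose $\delta$ last.
For each edge~$q$, entering $J$ with frame~$g$, change the $\ell_i$ in one block by $O(\delta)$, so that the duration is still $\Lambda$
and the wire ends at
\begin{equation}\label{eq6.1}
P_J+g\bigl(0,\delta(c(q)+\theta^*)\bigr).
\end{equation}
The cubes at the corners move with the corners, and those at the junctions stay fixed.
The implied constants here do not depend on $\delta$ or~$\theta$.

Now take $\xi^*=\xi_\theta$.
If the $i$-th segment of a wire runs from $N$ to~$N^*$, then the line with coordinate $y$ at $(N,g_i)$
is the line with coordinate $y+\ell_i(\theta-\theta^*)/\Lambda$ at $(N^*,g_i)$, with time shifted by~$\ell_i$.
Reflection at a corner changes the frame and preserves the coordinate.
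In view of \eqref{eq6.1}, an orbit that starts along the wire for $q$ with coordinate $y$ therefore arrives at the next junction,
after time~$\Lambda$, with coordinate
\begin{displaymath}
y+(\theta-\theta^*)+(c(q)+\theta^*)=y+c(q)+\theta.
\end{displaymath}
If $\vert y\vert\le R$, this orbit stays within $O(\delta)$ of the wire.
So for small $\delta$ it meets the intended facets, in their interiors, and no other obstacle.

For $(q,y)\in\XXX_\theta$, where $q$ enters $J$ with frame~$g$, let $\Phi(q,y)$ have position $P_J+g((0,\delta y)-b\xi_\theta)$ and velocity~$g\xi_\theta$.
Since the state is regular, the orbit passes through the junction as described above, and leaves along the edge prescribed by~$S$, with coordinate~$y$.
It then reaches $\Phi(T_\theta(q,y))$ at time~$\Lambda$.
By the choice of~$b$, for small $\delta$ the map $\Phi$ is injective and this is the first return.
Once $q$ and the outgoing edge are fixed, so is the sequence of facets, and the position is a Lipschitz function of $(y,t)$.
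Finally, the frame is the identity on at least one side of every junction, so the velocity $\xi_\theta$ occurs.
\end{proof}

\section{Completing the proof}\label{sec7}

We first choose the parameters.
For $d\ge4$, we have $k\ge3$, and we take $m=m_0=k+39$.
The left hand side of \eqref{eq2.1} is then $3m\le km$, and $\Theta=[0,\eta)$.
For $d=3$, we have $k=2$, and \eqref{eq2.1} holds with $m_0=m-41$ for any $m\ge42$.
In both cases,
\begin{equation}\label{eq7.1}
\log L=O(\log n)
\quad\mbox{and}\quad
\log(1/\lambda)=(m+1)\log M+O(\log n).
\end{equation}
So we can take $n$ large enough that $\log(4L)/\log(1/\lambda)\le\min\{\eps,1\}$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
As $\theta$ runs over $(0,\eta)^k$, the vectors $\xi_\theta$ in Lemma~\ref{lem6.4} give an open neighbourhood of the direction of~$\xi$.
Every direction is the image under $G$ of the direction of a vector $\xi$ with $\xi_0=1$, and $G$ takes aligned cubes to aligned cubes.
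So every direction has a neighbourhood that is served by some finite system of cubes.
By compactness, finitely many such systems serve all directions.

Translate these systems so that their balls are pairwise disjoint, and enclose the balls in a large axis-parallel cube.
Let $\PPP$ be this cube with the interiors of all the small cubes removed.
Then $\PPP$ is connected, and it is rational since the linear parts of all its reflections lie in~$G$.
The orbits given by Lemma~\ref{lem6.4} stay in their own ball, and so are billiard orbits in~$\PPP$.
Each of them has at some time the direction that it is meant to serve.
The result now follows from Lemma~\ref{lem6.1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $Y=\Rr^k/6R\Zz^k$.
Define $S$ on $Q\times Y$ as before, except that a test of $y_j$ now flips its bit when $y_j\in(0,3R)$ modulo~$6R$.
This agrees with the earlier definition at good states.
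Form a closed translation manifold $\MMM_0$ from the slabs $\{q\}\times[0,1]\times Y$, $q\in Q$,
by identifying $(q,1,y)$ with $(q^+,0,y^+)$, where $(q^+,y^+)=S(q,y)$.
Singularities arise only from tests, along the flat tori $y_j=0$ and $y_j=3R$ in the top of a slab.
There two sheets are joined crosswise, and the cone angle is~$4\pi$.

For $\theta\in(0,\eta)^k$, the map $\Phi(q,y)=(q,1/2,y-\theta/2)$ is a realization of $T_\theta$ in the linear flow with velocity $(1,\theta)$, with $\Lambda=1$.
Its orbits satisfy $\vert y\vert\le R+\eta\le2R$.
So all of them avoid the open region $2R<y_1<4R$ in the interior of every slab.

The vectors $(1,\theta)$ give an open set of directions, and finitely many rotations of this set cover the sphere.
Take the disjoint union of the corresponding rotated copies of~$\MMM_0$.
To connect two of its components, cut them along two small $(d-1)$-dimensional cubes that are translates of each other and lie in the avoided regions,
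and glue the sides crosswise.
This is a connected sum, and it creates only singularities of cone angle~$4\pi$.
After finitely many such operations, along disjoint cuts, we have a connected translation manifold in which all the realizations survive.
The result again follows from Lemma~\ref{lem6.1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Choose $m\ge42$ with $2(m-41)/(m+1)>2-\eps$.
By Lemma~\ref{lem2.2}(i) and \eqref{eq7.1}, the set $\Theta^2$ has Hausdorff dimension greater than $2-\eps$ when $n$ is sufficiently large.
Apply Lemma~\ref{lem6.4} with $\xi=e_0$, and enclose the ball in an axis-parallel cube to obtain a rational polyhedron.
By Lemma~\ref{lem6.1}, for every $\theta\in\Theta^2$ there is a half-infinite orbit with initial velocity $\xi_\theta$
whose closure has upper box dimension at most~$2$, and which is therefore not dense.
The directions of the vectors $\xi_\theta$ form a bi-Lipschitz image of~$\Theta^2$, and the theorem follows.
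\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHH25}
J.S. Athreya, N. B\'edaride, W.P. Hooper, P. Hubert.
Linear flows on translation prisms.
arXiv:2504.08955.

\bibitem{BC20}
J. Beck, W.W.L. Chen.
The Kronecker--Weyl equidistribution theorem and geodesics in $3$-manifolds.
arXiv:2012.09464.

\bibitem{BCY24a}
J. Beck, W.W.L. Chen, Y. Yang.
A note on density of geodesics.
arXiv:2403.19960.

\bibitem{BCY24b}
J. Beck, W.W.L. Chen, Y. Yang.
Uniformity of geodesic flow in non-integrable $3$-manifolds.
arXiv:2403.19958.

\bibitem{BCY24c}
J. Beck, W.W.L. Chen, Y. Yang.
Billiards in polyhedra: a method to convert $2$-dimensional uniformity to $3$-dimensional uniformity.
arXiv:2403.19954.

\bibitem{bennett73}
C.H. Bennett.
Logical reversibility of computation.
\textit{IBM J. Res. Develop.} \textbf{17} (1973), 525--532.

\bibitem{DRS12}
B. Durand, A. Romashchenko, A. Shen.
Fixed-point tile sets and their applications.
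\textit{J. Comput. System Sci.} \textbf{78} (2012), 731--764.

\bibitem{FT82}
E. Fredkin, T. Toffoli.
Conservative logic.
\textit{Internat. J. Theoret. Phys.} \textbf{21} (1982), 219--253.

\bibitem{gacs01}
P. G\'acs.
Reliable cellular automata with self-organization.
\textit{J. Statist. Phys.} \textbf{103} (2001), 45--267.

\bibitem{hutchinson81}
J.E. Hutchinson.
Fractals and self-similarity.
\textit{Indiana Univ. Math. J.} \textbf{30} (1981), 713--747.

\bibitem{KZ75}
A. Katok, A. Zemlyakov.
Topological transitivity of billiards in polygons.
\textit{Math. Notes} \textbf{18} (1975), 760--764.

\bibitem{KMS86}
S. Kerckhoff, H. Masur, J. Smillie.
Ergodicity of billiard flows and quadratic differentials.
\textit{Ann. of Math.} \textbf{124} (1986), 293--311.

\bibitem{MR25}
E. Miranda, I. Ramos.
Two-dimensional billiards are Turing complete.
arXiv:2512.19156.

\bibitem{RTY94}
J.H. Reif, J.D. Tygar, A. Yoshida.
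Computability and complexity of ray tracing.
\textit{Discrete Comput. Geom.} \textbf{11} (1994), 265--288.

\end{thebibliography}

\end{document}
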